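\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\p}{\partial}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\inte}{int}

\begin{document}
\title[Classification of scalar-flat K\"ahler toric metrics]{Classification of scalar-flat K\"ahler metrics on non-compact toric $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify complete scalar-flat K\"ahler toric $4$-manifolds, with no hypothesis on the topology, the asymptotics, the complex structure or the moment map. When the moment map is proper we show that completeness of any kind need not be assumed, and we decide which polygons, with finitely or infinitely many edges, carry a scalar-flat metric. The main step is a structure theorem for solutions of Abreu's equation on an arbitrary convex domain of the plane.
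\end{abstract}

\maketitle

\section{Introduction}
Using Donaldson's action-angle version \cite{d1,d2} of a construction of Joyce \cite{j}, Abreu and Sena-Dias \cite{as} found scalar-flat K\"ahler metrics on every strictly unbounded toric $4$-manifold. This means that the moment polygon is closed, has finitely many edges, and has two unbounded edges which are not parallel. Their metrics are the ALE metric of \cite{cs} and its generalised Taub-NUT deformations. The following is known about uniqueness.
\begin{itemize}
\item Sena-Dias \cite{sd} classifies the scalar-flat toric metrics on a strictly unbounded manifold whose complex structure is equivariantly biholomorphic to the standard one.
\item Weber \cite{w0,w1,w2} classifies the complete metrics whose moment image is a closed polygon with finitely many edges, other than a strip. He leaves open the strip and all images which are not closed.
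\item Feng \cite{f} constructs metrics with cusp ends, for which the image is not closed. She proves that they are unique among metrics with a prescribed expansion of the potential at the cusps, and asks whether this assumption is needed.
\end{itemize}
The goal of this paper is to remove these restrictions.

For us a toric $4$-manifold is a connected symplectic $4$-manifold $(X,\omega)$ with an effective Hamiltonian action of $\bbT^2=\bbR^2/2\pi\bbZ^2$. We do not require the moment map $\phi$ to be proper. We write $W=\phi(X)$ and $P=\inte W$. A toric metric is an invariant K\"ahler metric with K\"ahler form $\omega$. Two of them are identified if they differ by an equivariant holomorphic isometry preserving $\phi$. The recession cone of a closed convex set $C$ is $\rec C=\{v: C+v\subset C\}$. Lattice length is the length for which primitive integer vectors are unit vectors.

\begin{thm}\label{proper}
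Let $(X,\omega)$ be a toric $4$-manifold with proper moment map. Its polygon $\ov P$ may have infinitely many edges.
\begin{enumerate}
\item Every scalar-flat toric metric on $X$ is complete, and so appears in Theorem \ref{main}.
\item Suppose that $P$ contains no line. Then $X$ has a scalar-flat toric metric if and only if $P$ is unbounded and
\begin{equation}\label{crit}
\int_{\p P}\frac{ds}{1+t^2}<\infty ,
\end{equation}
where $s$ is Euclidean and $t$ is lattice arclength along $\p P$. In that case these metrics are in bijection with $\rec\ov P$.
\end{enumerate}
\end{thm}

For a strictly unbounded polygon (\ref{crit}) always holds. The apex of $\rec \ov P$ gives the ALE metric, its interior gives the generalised Taub-NUT metrics, and its boundary rays give the exceptional Taub-NUT type metrics of \cite{w1}. So Theorem \ref{proper} contains the classification in \cite{sd}, with no hypothesis on the complex structure.

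To state the general result we need a definition. A right-continuous map $\gamma:\bbR\to\bbR^2$ is \emph{regular} at $t_0$ if near $t_0$
\[
\gamma(t)=\gamma(t_0)+(t-t_0)e_\pm\qquad\text{for }\pm(t-t_0)\geq0,
\]
where $e_\pm$ are primitive integer vectors with $e_-=e_+$ or $\det(e_-,e_+)=1$. Let $E$ be the closed set where $\gamma$ is not regular, and let $C$ be the closed convex hull of $\gamma(\bbR)$. We call $\gamma$ a \emph{profile} if
\begin{enumerate}
\item[(a)] $C$ is unbounded, has interior points and contains no line, and $\gamma$ is a non-decreasing map into $\p C$, oriented with $C$ on its left;
\item[(b)] $\int_\bbR (1+t^2)^{-1}|d\gamma(t)|<\infty$;
\item[(c)] $E$ has measure zero.
\end{enumerate}
Let $\bbH=\{z=H+ir:r>0\}$. For a profile $\gamma$ and $v\in\rec C$ put
\begin{equation}\label{xgamma}
x(z)=r^2v+\frac{r^2}{2}\int_\bbR\frac{\gamma(t)\,dt}{|z-t|^3},\qquad V=\frac{\det(x_H,x_r)}{r}.
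\end{equation}
We will see that $V>0$. The profile is \emph{complete} if, for $v=0$, every path in $\bbH$ converging to a point of $E$ has infinite length for $V|dz|^2$.

As we recall in Section \ref{joyce}, a scalar-flat toric metric is specified by giving the moment coordinates $x$ as functions of $z$.

\begin{thm}\label{main}
Up to translations and the action of $SL(2,\bbZ)$ on $x$, the complete scalar-flat K\"ahler toric $4$-manifolds are exactly the following.
\begin{enumerate}
\item $W=\bbR^2$ and $X$ is a flat $\bbR^2\times\bbT^2$.
\item $W$ is a closed half-plane and $x=(H+\alpha r^2+\beta Hr^2,\,cr^2)$, with $\alpha\in\bbR$, $\beta\geq0$, $c>0$.
\item $P=\bbR\times(-a,a)$ is a strip and, in coordinates $(y,q)$ with $|q|\le1$,
\[
z=yq+i\sqrt{(y^2+k^2)(1-q^2)},\qquad x=\big(y+\alpha q+(1-q^2)\Phi(y),\,-aq\big).
\]
Here $\alpha\in\bbR$, and one of the following holds.
\begin{itemize}
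\item $k>0$, $y\in\bbR$, the strip $W$ is closed, and
\[
\Phi=b\big((y^2+k^2)\arctan (y/k)+ky\big)+b'(y^2+k^2),\qquad |b'|\leq\pi b/2 .
\]
\item $k=0$, $y>0$, the set $W$ contains an open half of each boundary line, and $\Phi=c_+y^2-c_-/y$ with $c_+\geq0$, $c_->0$.
\end{itemize}
\item $P$ contains no line and $x$ is given by (\ref{xgamma}) for a complete profile $\gamma$ and some $v\in\rec C$. Then $W=\inte C\cup\gamma(\bbR\setminus E)$, and the complete scalar-flat toric metrics with this moment image are in bijection with $\rec C$.
\end{enumerate}
\end{thm}

An edge of $W$ is a maximal segment contained in $W\setminus P$. When there are finitely many edges, case (4) takes a purely combinatorial form.

\begin{thm}\label{finite}
The sets $W$ with finitely many edges which occur in case (4) are exactly those obtained as follows. Take an unbounded convex polygon with finitely many sides and containing no line. Delete some pairwise disjoint closed bounded sides, of arbitrary slope, in such a way that the remaining sides are rational and the remaining vertices are Delzant.

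There are also complete profiles for which $E$ is a Cantor set. The corresponding manifolds have uncountably many ends.
\end{thm}

\begin{rems}\rm
For torus actions and images containing no line, case (4) proves Weber's conjecture \cite[Conjecture 2]{w1} that the boundary data leave at most two free parameters. It also answers Feng's question for complete metrics. Weber's Conjecture 1 in \cite{w1} predicts that $W$ contains its terminal rays and has a polygon as its closure. This is true in the setting of the first part of Theorem \ref{finite}, and false for the strips with $k=0$.

The metrics in case (2) are Weber's. Those in case (3) belong to LeBrun's hyperbolic ansatz \cite{l}. For $\Phi=0$ they are locally the product of a round sphere and a hyperbolic plane. In the hyperk\"ahler setting, examples of infinite topological type go back to \cite{akl}.

When $E$ is infinite, completeness of a profile remains a condition on the explicit function $V$. We do not reduce it to a combinatorial one.
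\end{rems}

The proofs in \cite{sd,w1} show that $z$ is a global coordinate by using its behaviour along a closed, connected, polygonal boundary. We cannot do this. Instead we prove in Section \ref{mapz} that $z$ is a rational function of degree at most two in a uniformising coordinate, assuming only that the gradient of the potential blows up at $\p P$. After this, as in \cite{sd}, where the idea is credited to Wright, we regard $x/r^2$ as a harmonic function in five dimensions.

\section{Toric $4$-manifolds and symplectic potentials}
We use the following standard facts.

The orbit space $X/\bbT^2$ is a surface with corners. The moment map induces a local embedding $x$ of it in $\bbR^2$, modelled on the quadrant up to translations and $SL(2,\bbZ)$. A contractible surface with corners equipped with such a local embedding is the orbit space of a unique toric manifold. If $\phi$ is proper, then $x$ is an embedding onto a closed convex set. See \cite{kl}.

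Over the interior of the orbit space a toric metric is locally of the form
\[
g=u_{ij}\,dx_i\,dx_j+u^{ij}\,d\theta_i\,d\theta_j ,
\]
where the symplectic potential $u(x)$ has positive definite Hessian $(u_{ij})$ with inverse $(u^{ij})$. We write $G=u_{ij}dx_idx_j$ for the quotient metric, and
\[
\xi=(u_{x_1},u_{x_2}),\qquad r=(\det\Hess u)^{-1/2}.
\]
If the orbit space is contractible, $G$ determines $g$. The metric $g$ is complete if and only if the quotient is.

Near a boundary point let $\ell$ be the primitive affine function defining the edge, or let $\ell$ range over the two such functions at a vertex. The condition for $g$ to extend smoothly is local, and it reads \cite{a2,acgt}
\begin{equation}\label{guillemin}
u-\tfrac12\textstyle\sum\ell\log\ell\ \text{ is smooth},\qquad r^2/\prod\ell\ \text{ is smooth and positive}.
\end{equation}
Finally, $g$ is scalar-flat if and only if \cite{a1}
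\begin{equation}\label{abreu}
\sum_{i,j}\frac{\p^2u^{ij}}{\p x_i\p x_j}=0 .
\end{equation}

Convexity in the next lemma, and the length estimate behind it, are due to Weber \cite{w2}. We give a proof because we also need injectivity.

\begin{lemma}\label{convex}
Suppose that $g$ is complete or that $\phi$ is proper. Then $x$ is an embedding of $X/\bbT^2$ onto $W$, the set $P$ is convex and is the image of the interior of $X/\bbT^2$, and $|\xi|\to\infty$ at every point of $\p P$.
\end{lemma}
\begin{proof}
By (\ref{guillemin}), $|\xi|\to\infty$ at boundary points of the orbit space. This settles the proper case, so let $g$ be complete. The form $d\xi$ is globally defined and closed on the interior. Call a path $c$ in the interior, defined on $[0,1]$, a segment if $x\circ c$ is affine. Its energy is
\begin{equation}\label{energy}
\big(x(c(1))-x(c(0))\big)\cdot\int_c d\xi .
\end{equation}

Take a segment from $p$ to $p_0$ and a segment $\tau\mapsto p_\tau$. We claim that the first deforms to a segment $c_\tau$ from $p$ to $p_\tau$ for every $\tau$. The set of $\tau$ up to which this is possible is open. As long as it is possible, $\int_{c_\tau}d\xi$ equals the integral along the broken path through $p_0$, so the energies are bounded. By completeness and the Arzel\`a--Ascoli theorem, as $\tau$ increases to a limit a subsequence of the $c_\tau$ converges to a path $c$ with $x\circ c$ affine. Suppose $c$ meets the boundary at a time in $(0,1)$. Some $\ell$ vanishes there, and since it is affine and non-negative along $c$, it vanishes at nearby times. So the set of such times is open and closed in $(0,1)$, which is absurd because $c(0)$ is an interior point. Thus $c$ is a segment and the claim follows.

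Any two interior points are joined by a broken segment, hence by a segment. So $x$ maps the interior homeomorphically onto a convex open set $P'$. Let $p$ be a boundary point, and let $N$ be a neighbourhood of $p$ which $x$ maps homeomorphically onto a sector of a small disc $B$ centred at $x(p)$. The image of the interior points of $N$ is open in $P'\cap B$. It is also closed there, since a sequence cannot converge both to an interior point and to a boundary point. Hence it equals $P'\cap B$. Therefore $x(p)\in\p P'$, and any sequence of interior points whose images tend to $x(p)$ tends to $p$. It follows that $x$ is an embedding and $P'=P$.

A sequence in $P$ tending to a point of $\p P\setminus W$ leaves every compact subset of $W$, so its distance from a base point tends to infinity. By (\ref{energy}), $|\xi|\to\infty$ along it.
\end{proof}

From now on we identify the orbit space with $W$ and write $\p W=W\setminus P$.

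\section{Joyce's construction in action-angle coordinates}\label{joyce}
We recall the construction of \cite{d1} in the form we need. Let $*$ be the Hodge star of $G$. Diagonalising $\Hess u$ at a point by a rotation, one checks that
\begin{equation}\label{conj}
d\xi_1=-r^{-1}{*dx_2},\qquad d\xi_2=r^{-1}{*dx_1}.
\end{equation}
So in any conformal coordinate $w=w_1+iw_2$ the functions $x_1,x_2$ solve
\[
Lf:=\Delta f-\nabla\log r\cdot\nabla f=0 .
\]
The cofactor matrix $u^{ij}/r^2$ is divergence free, and this gives
\begin{equation}\label{dH}
-{*dr}=\tfrac12\big(\p_ju^{2j}\,dx_1-\p_ju^{1j}\,dx_2\big).
\end{equation}
Thus (\ref{abreu}) says that $r$ is harmonic. We then let $H$ be a primitive of (\ref{dH}). The function $z=H+ir$ is holomorphic, and is defined up to a real constant.

Conversely, let $r$ be a positive harmonic function on a simply connected domain in $\bbC$. Let $x$ solve $Lx=0$, with
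\[
V=r^{-1}\det(x_{w_1},x_{w_2})>0 .
\]
Define $\xi$ by (\ref{conj}). Then $\sum dx_i\otimes d\xi_i=V|dw|^2$. So locally $\xi$ is the gradient of a function $u(x)$, with $G=V|dw|^2$ and $\det\Hess u=r^{-2}$, and $u$ solves (\ref{abreu}).

\begin{lemma}\label{bdry}
For a scalar-flat metric, $H$ and $r^2$ are smooth on $W$. On $\p W$, oriented with $P$ on the left, $r=0$ and $H$ is lattice arclength. Near each point of $\p W$ the map $z$ is a homeomorphism onto a half-disc in $\ov\bbH$. Away from the vertices, $(H,r^2)$ are smooth coordinates near $\p W$.
\end{lemma}
\begin{proof}
By (\ref{guillemin}) the $u^{ij}$ are smooth on $W$, and so is $H$ by (\ref{dH}). Along an edge $x_2=0$ we have $u^{12}=O(x_2)$ and $u^{22}=2x_2+O(x_2^2)$. So $\p_ju^{2j}=2$ and $dH=dx_1$ on the edge. Since $r^2$ is a positive multiple of $x_2$, the functions $H$ and $r^2$ are coordinates there. At the vertex of the standard quadrant, $dH=dx_1-dx_2$ and $r^2$ is a positive smooth multiple of $x_1x_2$. Near the vertex, each level curve of $H$ therefore starts on $\p W$, and $r$ increases strictly along it. So $z$ is a local homeomorphism there too.
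\end{proof}

For the converse let $a_1=(|z|+H)/2$ and $a_2=(|z|-H)/2$. The two local models are $x^0=(H,0)$ for an edge and $x^0=(a_1,a_2)$ for a vertex.

\begin{lemma}\label{smooth}
Suppose that $w=z$ and that $x=x^0+r^2f$ near $z=0$, where $f$ is smooth in $(H,r^2)$. In the edge case suppose also that $f_2(0)>0$. Then $x$ maps a neighbourhood of $0$ in $\ov\bbH$ homeomorphically onto a neighbourhood of $0$ in the half-plane or the quadrant, and (\ref{guillemin}) holds. In the edge case $V=2f_2$ on $r=0$.
\end{lemma}
\begin{proof}
The functions conjugate to $x^0$ under (\ref{conj}) are $\xi^0=(0,\log r)$ and $\xi^0=\frac12(\log a_1,\log a_2)$ respectively. The difference $\xi-\xi^0$ is smooth in $(H,r^2)$, because
\[
r^{-1}{*d(r^2f)}=f_H\,r\,dr-(2f+rf_r)\,dH .
\]
In the edge case $x=(H+r^2f_1,r^2f_2)$ is a local diffeomorphism of the half-plane with coordinates $(H,r^2)$. In the vertex case $H=a_1-a_2$ and $r^2=4a_1a_2$, so
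\[
x=\big(a_1(1+4a_2f_1),\,a_2(1+4a_1f_2)\big)
\]
is a local diffeomorphism of the quadrant. Both parts of (\ref{guillemin}) follow. The last assertion follows from $V=2\det(x_H,\p x/\p (r^2))$.
\end{proof}

\section{The map $z=H+ir$}\label{mapz}
Let $P$ be an unbounded convex open set. If $P$ is not a strip it has one end. This is represented by a decreasing sequence of connected open sets $N_j\subset P$ which eventually avoid any bounded set and have bounded complements in $P$. A strip has two ends, each represented by a sequence of half-strips. Let $\bbD$ be the unit disc and let $\Pi_\zeta(w)=(1-|w|^2)/|w-\zeta|^2$ be the Poisson kernel. The goal of this section is the following theorem.

\begin{thm}\label{structure}
Let $u$ be a smooth solution of (\ref{abreu}) with positive definite Hessian on a convex open set $P\subset\bbR^2$. Suppose that $|\xi|\to\infty$ at every point of $\p P$. If $P=\bbR^2$, then $u$ is quadratic. Otherwise $P$ is unbounded, there is a conformal diffeomorphism $\psi:\bbD\to(P,G)$, and the following hold.
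\begin{enumerate}
\item For each end, the closures of the sets $\psi^{-1}(N_j)$ shrink to a single point of $\p\bbD$, which we call an end point. In particular $\psi$ is bounded outside any neighbourhood of the end points.
\item $r\circ\psi$ is a non-negative linear combination of the Poisson kernels at the end points.
\end{enumerate}
\end{thm}

The case $P=\bbR^2$ is the Bernstein theorem of Li and Jia \cite{lj}; see also \cite{z}. We do not use it in the proof.

\subsection{A barrier}
The point of the next lemma is that it is uniform in $r$.

\begin{lemma}\label{barrier}
For every $\delta\in(0,1)$ there is $s(\delta)<1$ with the following property. Let $r$ be any positive harmonic function on $\bbD$, and let $f\in C(\ov\bbD)$ solve $Lf=0$ in $\bbD$. If $f\geq-1$ everywhere and $f=1$ on a boundary arc of length $\delta$, then $f(w)\geq1/2$ for some $w$ with $|w|\leq s(\delta)$.
\end{lemma}
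\begin{proof}
Normalise $r(0)=1$. Harnack's inequality gives
\[
\frac{1-|w|^2}{4}\leq r(w)\leq \frac{2}{1-|w|}.
\]
If $h$ is positive and harmonic, then
\[
L(r^{1/2}h)=-\tfrac34\,r^{-3/2}|\nabla r|^2h\leq0 .
\]
Let $\zeta_1,\zeta_2$ be the ends of the arc, let $d=|\zeta_1-\zeta_2|$, and put $b=r^{1/2}(\Pi_{\zeta_1}+\Pi_{\zeta_2})$. On the chord from $\zeta_1$ to $\zeta_2$ write $d_i=|w-\zeta_i|$. There $1-|w|^2=d_1d_2$ and $d_1+d_2=d$, so
\[
b\geq\frac{d_1^2+d_2^2}{2\sqrt{d_1d_2}}\geq\frac d2 .
\]
By the maximum principle, $f-1+4b/d\geq0$ between the chord and the arc. If $\zeta_0$ is the midpoint of the arc, then $b(s\zeta_0)\leq A_\delta(1-s)^{1/2}$, where $A_\delta$ depends only on $\delta$. Take $w=s\zeta_0$ with $s$ close enough to $1$.
\end{proof}

\subsection{The ends are points}
We use the classical fact that a compact arc $\Gamma\subset\bbD\setminus\{0\}$ of diameter at least $d$ has harmonic measure at least $c(d)>0$ at the origin of $\bbD\setminus\Gamma$; see \cite{frw}.

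\begin{lemma}\label{ends}
Let $\psi:\bbD\to(P,G)$ be a conformal diffeomorphism, and translate so that $\psi(0)=0$. For every $d>0$ there is $M$ such that every compact arc $\Gamma\subset P\setminus[-M,M]^2$ has $\operatorname{diam}\psi^{-1}(\Gamma)<d$.
\end{lemma}
\begin{proof}
Choose $\delta\in(0,1)$ with $2\delta/\pi<c(d)$, and then
\[
M>2\max_{|w|\leq s(\delta)}|\psi(w)| .
\]
Let $Q=(-M,M)^2$. Let $P'$ be a relatively compact convex open subset of $P$ containing $0$ and $\Gamma$, and put $K=P'\cap Q$. Since $\psi^{-1}(K)$ is a Jordan domain, there is a conformal map $\chi:\bbD\to (K,G)$ with $\chi(0)=0$ which extends to a homeomorphism of the closures. Each side of $Q$ meets $\p K$ in a segment, possibly empty, which corresponds to an arc of $\p\bbD$.

Suppose one of these four arcs has length at least $\delta$. Apply Lemma \ref{barrier} to the appropriate function $\pm x_i\circ\chi/M$. We find $w$ with $|w|\leq s(\delta)$ and $|\chi(w)|\geq M/2$. By the Schwarz lemma $|\psi^{-1}(\chi(w))|\leq s(\delta)$, which contradicts the choice of $M$.

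Hence $\p K\cap\p Q$ has harmonic measure at most $2\delta/\pi$ at $0$ in $K$. By the maximum principle the same bound holds for $\Gamma$ in $P'\setminus\Gamma$. Letting $P'$ increase to $P$, we get the bound for $\Gamma$ in $P\setminus\Gamma$. It is less than $c(d)$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{structure}}
The surface $(P,G)$ is conformal to $\bbC$ or to $\bbD$. In the first case the positive harmonic function $r$ is constant, so $x_1$ and $x_2$ are harmonic. The quotient $\p_wx_1/\p_wx_2$ is entire, and it is never real because $x$ is a diffeomorphism. So it is constant. The matrix $u^{ij}=\langle dx_i,dx_j\rangle$ is then a function times a constant matrix, and its determinant $r^2$ is constant. Thus $u$ is quadratic, and the hypothesis on $\xi$ forces $P=\bbR^2$.

In the second case, Lemma \ref{ends} shows that the diameter of $\psi^{-1}(N_j)$ tends to zero, which proves (1). It also shows that $P\neq\bbR^2$, since otherwise each $\psi^{-1}(N_j)$ would contain an annulus adjacent to $\p\bbD$.

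To prove (2), regard all functions as defined on $\bbD$. By the Herglotz theorem $r=\int\Pi_\zeta\,dm(\zeta)$ for a non-zero positive measure $m$ on $\p\bbD$. Let
\[
F=\log(1+\xi_1^2)+\log(1+\xi_2^2),\qquad U_M=\{w\in\bbD:|x(w)|<M\}.
\]
By (\ref{conj}), $r|\nabla\xi_2|^2dA=dx_1\wedge d\xi_2$. The map $(x_1,\xi_2)$ is injective, because $\xi_2$ is strictly increasing on each vertical segment of $P$. Therefore
\[
\int_{U_M}r\,|\nabla\log(1+\xi_2^2)|^2dA\leq 2M\int_\bbR\Big(\frac{2t}{1+t^2}\Big)^2dt<\infty .
\]
The same holds for $\xi_1$. By Tonelli's theorem, for $m$-almost every $\zeta$,
\begin{equation}\label{finiteenergy}
\int_{U_M}\Pi_\zeta\,|\nabla F|^2dA<\infty\qquad\text{for all }M\in\mathbb N .
\end{equation}

Suppose that $\zeta$ is not an end point. By (1), some $U_M$ contains all points of $\bbD$ near $\zeta$. As $w\to\zeta$, the point $x(w)$ stays bounded and leaves every compact subset of $P$, so $F\to\infty$. Map $\bbD$ conformally onto the upper half-plane, sending $\zeta$ to $\infty$. In polar coordinates $(\rho,\vartheta)$ the kernel $\Pi_\zeta$ becomes a multiple of $\rho\sin\vartheta$. If (\ref{finiteenergy}) held, then $\int^\infty\rho^2F_\rho^2\,d\rho$ would be finite on almost every ray. By the Cauchy--Schwarz inequality $F$ would be bounded at infinity on these rays, which is false.

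So $m$ is carried by the end points. Since $m\neq0$ there is at least one end point, and $P$ is unbounded. \qed

\section{Construction of the metrics}
\subsection{The metrics of a profile}
Let $\gamma$ be a profile and write $\rho_t=|z-t|$. The kernel $r^2/2\rho_t^3$ solves $Lf=0$ and has integral $1$ in $t$. It transforms the functions $t$ and $|t|$ into $H$ and $|z|$. Condition (b) implies that $\gamma(t)=o(t^2)$ and that the integral in (\ref{xgamma}) converges. Integration by parts, which uses only (b), gives
\begin{equation}\label{derivs}
x_H=\frac{r^2}{2}\int\frac{d\gamma(t)}{\rho_t^3},\qquad x_r=2rv+\frac r2\int\frac{(t-H)\,d\gamma(t)}{\rho_t^3}.
\end{equation}
Hence $V=V_0+V_1$, where
\begin{equation}\label{V}
V_0=\frac{r^2}{4}\iint_{s<t}\frac{(t-s)\det(d\gamma(s),d\gamma(t))}{\rho_s^3\,\rho_t^3},\qquad V_1=r^2\int\frac{\det(d\gamma(s),v)}{\rho_s^3}.
\end{equation}

By (c) we have $|d\gamma|\geq dt$. So $\gamma$ is strictly increasing and tends to infinity in both directions. Each jump of $\gamma$ spans a segment of $\p C$. Write $d\gamma=\tau\,|d\gamma|$. The unit vector $\tau(t)$ turns counterclockwise, through a total angle at most $\pi$. If $\tau_\pm$ are its limits at $\pm\infty$, then $\rec C$ is spanned by $\tau_+$ and $-\tau_-$. It follows that both integrands in (\ref{V}) are non-negative. Also $V_0>0$, because $\gamma(\bbR)$ does not lie in a line. This is a continuous form of the positivity arguments in \cite{j,cs,as}.

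Let $J=[t_1,t_2]$ with $t_1\leq t_2$. We call $J$ a \emph{bend} if the vector $D=d\gamma(J)$ is non-zero and its direction lies strictly between $\tau(t_1-)$ and $\tau(t_2+)$. All sufficiently large intervals are bends. A bend consisting of one point is called a \emph{cusp}. It is a jump of $\gamma$ along a side of $C$ which has a corner at each end.

\begin{lemma}\label{bend}
If $J$ is a bend and $t_0\in J$, there is $c>0$ such that $V_0\geq c|z-t_0|^{-2}$ whenever $|z-t_0|\geq2|J|$.
\end{lemma}
\begin{proof}
The total turning is at most $\pi$, so $|\det(D,\tau(t))|$ is bounded below for $t\notin J$. Let $T=[H+r,H+2r]$ if $H\geq t_0$, and $T=[H-2r,H-r]$ otherwise. For $s\in J$ and $t\in T$ we have
\[
|t-s|\geq\tfrac12|z-t_0|,\qquad \rho_s\leq2|z-t_0|,\qquad \rho_t\leq3r .
\]
In (\ref{V}) keep only the pairs with one point in $J$ and the other in $T$, and use $|d\gamma|\geq dt$ on $T$. This gives $V_0\geq c\,r^2|z-t_0|^{-2}r^{-3}|T|$, and $|T|=r$.
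\end{proof}

\begin{lemma}\label{indep}
The ratio $V_1/V_0$ is bounded on bounded subsets of $\bbH$.
\end{lemma}
\begin{proof}
By linearity and symmetry we may take $v=\tau_+$. Fix a bounded subset of $\bbH$, and a compact interval $I$ containing its real parts well in its interior. On this subset $V_0\geq cr^2$, while the points $s\notin I$ contribute $O(r^2)$ to $V_1$.

There is a compact interval $J$ to the right of $I$ such that $D=d\gamma(J)$ satisfies
\[
\det(\tau(s),\tau_+)\leq A\det(\tau(s),D)\qquad(s\in I)
\]
for a constant $A$. Indeed, if $\tau$ is eventually constant, take $D$ parallel to $\tau_+$. Otherwise take the direction of $D$ strictly between those occurring on $I$ and $\tau_+$. The part of $V_0$ with $s\in I$ and $t\in J$ now bounds the remaining part of $V_1$, up to a constant.
\end{proof}

\begin{prop}\label{exist}
A profile $\gamma$ and a vector $v\in\rec C$ define a scalar-flat K\"ahler toric $4$-manifold with orbit space $\ov\bbH\setminus E$. It is complete if and only if $\gamma$ is complete. In that case its moment image is $\inte C\cup\gamma(\bbR\setminus E)$.
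\end{prop}
\begin{proof}
Consider a regular point. After translations and a change in $SL(2,\bbZ)$, it is $t=0$, with $\gamma(0)=0$, $e_+=(1,0)$, and $e_-=(1,0)$ or $(0,-1)$. Let $\gamma^0(t)=te_\pm$ for $\pm t\geq0$. The integral in (\ref{xgamma}) transforms $\gamma^0$ into the model $x^0$. So $x=x^0+r^2f$ with
\begin{equation}\label{f}
f=v+\frac12\int\frac{\gamma(t)-\gamma^0(t)}{\rho_t^3}\,dt .
\end{equation}
This is smooth in $(H,r^2)$ near $0$, since $\gamma=\gamma^0$ near $0$. In the edge case $C\subset\{x_2\geq0\}$, so $f_2>0$. Lemma \ref{smooth} now gives the manifold and its metric.

Consider a path in $\bbH$ which eventually leaves each compact subset of $\ov\bbH\setminus E$. If it is unbounded, it has infinite length by Lemma \ref{bend}. If it is bounded, its limit set is a connected subset of the null set $E$, so it converges to a point of $E$. Together with Lemma \ref{indep}, this proves the statement on completeness.

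In the complete case, Lemma \ref{convex} shows that $x$ is an embedding and that $x(\bbH)$ is convex and open. The closure of $x(\bbH)$ contains $\gamma(\bbR\setminus E)$, and hence $C$. On the other hand $x-r^2v$ is an average of values of $\gamma$, so $x(\bbH)\subset C$. Thus $x(\bbH)=\inte C$.
\end{proof}

\subsection{Half-planes and strips}\label{strips}
In case (2) of Theorem \ref{main} we have $Lx=0$ and $V=2c(1+\beta r^2)\geq2c$. Lemma \ref{smooth} applies along the real axis. So we get a complete scalar-flat metric.

For case (3) let $w=\sigma+i\vartheta$ range over $S=\bbR\times(0,\pi)$. For $A_+>0$ and $A_-\geq0$ put
\begin{equation}\label{stripcoords}
\begin{gathered}
z=A_+e^w-A_-e^{-w},\qquad R(\sigma)=A_+e^\sigma+A_-e^{-\sigma},\\
y=R'(\sigma),\qquad q=\cos\vartheta,\qquad k^2=4A_+A_- .
\end{gathered}
\end{equation}
Then $H=yq$, $r=R\sin\vartheta$ and $R^2=y^2+k^2$. The range of $y$ is $\bbR$ if $k>0$, and $(0,\infty)$ if $k=0$. The operator $L$ becomes
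\[
L=\p_\sigma^2-\frac{R'}{R}\p_\sigma+(1-q^2)\p_q^2=(y^2+k^2)\p_y^2+(1-q^2)\p_q^2 .
\]
So the map $x$ in case (3) solves $Lx=0$ if and only if
\begin{equation}\label{Phi}
(y^2+k^2)\Phi''=2\Phi ,
\end{equation}
and then $V=a\big(1+(1-q^2)\Phi'\big)$.

The general solution of (\ref{Phi}) is the one displayed in Theorem \ref{main}, with arbitrary coefficients. For $k>0$ we have
\[
\Phi'=2b\big(y\arctan(y/k)+k\big)+2b'y ,
\]
and $y\arctan(y/k)+k-\pi|y|/2$ is positive and tends to zero at infinity. So $\Phi'\geq0$ exactly when $|b'|\leq\pi b/2$. For $k=0$, we have $\Phi'\geq0$ exactly when $c_\pm\geq0$.

Near $\p S$, the pairs $(y,q)$ and $(H,r^2)$ are equivalent smooth coordinates. On $q=1$ we have $x=(H+\alpha,-a)$, and on $q=-1$ we have $-x=(H+\alpha,-a)$. So Lemma \ref{smooth} applies along both lines. Since $V\geq a$, the metric is complete. By Lemma \ref{convex} its moment image is convex. If $k>0$ it is therefore the closed strip. If $k=0$, then $x_1$ is unbounded below exactly when $c_->0$, and in that case the image is as stated in Theorem \ref{main}.

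\section{Uniqueness}
In this section $g$ is a scalar-flat toric metric, and either $g$ is complete or $\phi$ is proper. We show that $g$ is on the list in Theorem \ref{main}. By Lemma \ref{convex}, Theorem \ref{structure} applies. If $P=\bbR^2$ we are in case (1), so assume that $P\neq\bbR^2$.

If there is just one end point, $r$ is a multiple of one Poisson kernel. Then $z:P\to\bbH$ is a biholomorphism sending the end point to $\infty$, and we put $w=z$ and $\Sigma=\bbH$. If there are two end points, we choose a conformal map $w$ of $P$ onto $\Sigma=S$ sending them to $\sigma=\pm\infty$. Interchanging the ends if necessary, $z$ then has the form (\ref{stripcoords}). In both cases $x$ is bounded on bounded subsets of $\Sigma$. We write $\p\Sigma$ for the boundary in $\bbC$, and $G=V|dw|^2$.

\begin{lemma}\label{extend}
The map $w$ extends to a homeomorphism of $W$ onto $\Sigma\cup O$, where $O$ is open in $\p\Sigma$. If a path in $\Sigma$ of finite $G$-length converges to a point of $\p\Sigma$, then this point lies in $O$. If $\phi$ is proper, then $O=\p\Sigma$.
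\end{lemma}
\begin{proof}
By Lemma \ref{bdry}, $z$ identifies a bounded neighbourhood of $p\in\p W$ with a half-disc. On this half-disc, $\psi^{-1}$ is conformal and tends to $\p\bbD$ along the diameter. By Schwarz reflection it extends to a homeomorphism onto a neighbourhood of a boundary point of $\ov\bbD$. This is not an end point, as $x$ is bounded near it. Distinct points of $W$ have disjoint neighbourhoods, so the extension is injective.

If $g$ is complete, a path of finite length converges in $W$, which gives the second assertion. If $\phi$ is proper, $W$ is closed. Since $x$ is bounded along any path converging to a point of $\p\Sigma$, such a path accumulates in $W$, and so $O=\p\Sigma$.
\end{proof}

\begin{lemma}\label{riesz}
Let $f\geq0$ solve $Lf=0$ on $\bbH$, where $r=\operatorname{Im}z$. Then
\[
f=cr^2+\frac{r^2}{2}\int\frac{d\nu(t)}{\rho_t^3},
\]
where $c=\lim_{r\to\infty}f(ir)/r^2\geq0$. The positive measure $\nu$ is the vague limit of $f\,dH$ as $r\to0$, and $\int(1+|t|)^{-3}d\nu<\infty$.
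\end{lemma}
\begin{proof}
We have $L(r^2h)=r^2(h_{HH}+h_{rr}+3h_r/r)$. So $f/r^2$ is a non-negative harmonic function on the complement of a line in $\bbR^5$, with $r$ the distance to the line. A line is polar, so this function extends to a non-negative superharmonic function on $\bbR^5$. By the Riesz decomposition theorem it is a constant plus the Newtonian potential of a measure on the line; see \cite{ag}. The formula for $c$ follows by dominated convergence. The formula for $\nu$ holds because $r^2/2\rho_t^3$ is an approximate identity.
\end{proof}

\subsection{The case where $P$ contains no line}
Here $P$ has one end, and two independent affine functions are positive on $P$. Apply Lemma \ref{riesz} to them. They are bounded on bounded subsets of $\bbH$, so their measures have locally bounded densities. Hence $x$ has the form (\ref{xgamma}), with $\gamma$ locally bounded and
\begin{equation}\label{growth}
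\int\frac{|\gamma(t)|\,dt}{(1+|t|)^3}<\infty .
\end{equation}
Every affine function which is positive on $P$ has linear part non-negative on $v$. So $v\in\rec\ov P$. At each Lebesgue point of $\gamma$ we have $\gamma(t)=\lim_{r\to0}x(t+ir)$. This limit lies in $\p P$, because $x:\bbH\to P$ is a homeomorphism. We now show that $\gamma$ is a complete profile.

\emph{Monotonicity.} Let $t_1<t_2$ be Lebesgue points. A ray in $P$ is mapped by $z$ to an arc tending to $\infty$. Join its initial point to $t_1$ and to $t_2$ by arcs in $\bbH$ which end vertically, so that the three arcs meet only at their common initial point. The homeomorphism $x$ preserves orientation, and so it preserves the cyclic order of the three arcs. Their images are disjoint arcs in $P$ ending at infinity, at $\gamma(t_1)$ and at $\gamma(t_2)$. So $\gamma(t_1)\leq\gamma(t_2)$ along $\p P$. Changing $\gamma$ on a null set, we make it non-decreasing and right-continuous.

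\emph{Growth.} Let $s(t)$ be the Euclidean arclength coordinate of $\gamma(t)$ on $\p P$. Convexity gives $|s|\leq A(1+|\gamma|)$. Since $s$ is monotone, (\ref{growth}) implies that $s=o(t^2)$ and $\int(1+t^2)^{-1}ds(t)<\infty$. This proves (b), so (\ref{derivs}) holds.

\emph{Regularity almost everywhere.} The kernels $r^2/2\rho_t^3$ and $r|t-H|/2\rho_t^3$ both have integral $1$ in $H$. For $r<1$ and bounded $H$ they are $O(t^{-2})$ at infinity. So for each $M$, (\ref{derivs}) bounds $\int_{-M}^M|x_H|\,dH$ and $\int_{-M}^M|x_r|\,dH$ uniformly for $r<1$. Since $V\leq|x_H||x_r|/r$, the Cauchy--Schwarz inequality gives
\[
\int_0^1\!\!\int_{-M}^M\sqrt V\,dH\,dr\leq A\int_0^1r^{-1/2}dr<\infty .
\]
So almost every vertical segment has finite length, and $O$ has full measure by Lemma \ref{extend}. By Lemma \ref{bdry}, $\gamma$ is regular on $O$. This proves (c).

\emph{The convex hull.} It now follows that $|d\gamma|\geq dt$, so $\gamma$ runs to infinity along $\p P$ in both directions. Hence $C\subset\ov P$ and these two sets have the same recession cone. Then (\ref{xgamma}) gives $P\subset C$. So $C=\ov P$ and (a) holds.

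\emph{Completeness.} By Lemma \ref{extend}, no path of finite length converges to a point of $E\subset\bbR\setminus O$. By Lemma \ref{indep} the profile is complete. Regular points are at finite distance by Proposition \ref{exist}, so $O=\bbR\setminus E$. Thus $g$ is the metric defined by $(\gamma,v)$.

Finally, $W$ determines $\gamma$ up to a translation of $t$. Indeed, as $E$ is null, the difference of two regular parameters is the total lattice length of the edges of $W$ between the corresponding points. The vector $v=\lim_{r\to\infty}x/r^2$, with $H$ fixed, is determined by $g$. With Proposition \ref{exist}, this gives the bijection in case (4).

\subsection{The half-plane}
After a translation and a change in $SL(2,\bbR)$, we have $P=\{x_2>0\}$. As $z$ tends to a real point, $x$ stays bounded and approaches $\p P$, so $x_2\to0$. By Lemma \ref{riesz}, $x_2=cr^2$ with $c>0$, and hence $V=2c\,\p_Hx_1$.

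Since $x_1$ is bounded on bounded sets, $V$ is integrable on bounded rectangles. So almost every vertical segment has finite length, and $O\neq\emptyset$. In particular $\p P$ is rational, and we may take the change of coordinates in $SL(2,\bbZ)$. By Lemma \ref{bdry}, $V$ extends continuously to $O$ with value $2c$. An endpoint of a component of $O$ would be the limit of a path of finite length running close to that component. So $O=\bbR$ by Lemma \ref{extend}.

The function $V$ is positive and solves $LV=0$, because $L$ commutes with $\p_H$. By Lemma \ref{riesz}, $V=2c(1+\beta r^2)$ with $\beta\geq0$. So $x_1=H+\beta Hr^2+h(r)$, and $Lh=0$ gives $h=\alpha r^2$ up to a constant. This is case (2).

\subsection{The strip}
We normalise $P=\bbR\times(-a,a)$ in the same way. As above, $|x_2|\to a$ at each point of $\p\Sigma$. By continuity $x_2$ has a constant boundary value $\pm a$ on each line of $\p\Sigma$. If the two end points coincided, Lemma \ref{riesz} would show that $a+x_2$ or $a-x_2$ is a multiple of $r^2$. This is impossible for a bounded non-constant function. So $\Sigma=S$, and we use the coordinates (\ref{stripcoords}).

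We need a maximum principle for the operators
\[
L_\pm=\p_\sigma^2\pm\frac{R'}{R}\p_\sigma+(1-q^2)\p_q^2,\qquad L_-=L .
\]
Since $|R'/R|\leq1$, the function
\[
\Psi=\sqrt{1+\sigma^2}+2-(1+q)\log(1+q)-(1-q)\log(1-q)
\]
satisfies $L_\pm\Psi\leq0$. It is positive and tends to infinity with $|\sigma|$. Let $f$ be a solution of $L_\pm f=0$ which is continuous on $\ov S$, bounded below, and non-negative on $\p S$. Then $f+\epsilon\Psi\geq0$ for all $\epsilon>0$, and so $f\geq0$.

In particular, bounded solutions are determined by their boundary values. As $x_2$ is not constant, its two boundary values differ. Replacing $x$ by $-x$ if necessary, we get $x_2=-aq$. Hence
\[
V=aU,\qquad U=\p_yx_1>0,\qquad L_+U=0 ,
\]
where the last equation is the $y$-derivative of $Lx_1=0$.

The argument for the half-plane now applies to each boundary line. The function $V$ is integrable on bounded rectangles, so $O$ meets both lines and the strip is rational. By Lemma \ref{bdry}, $U$ is smooth in $(y,q)$ up to $O$ and equals $1$ there. It follows that $O=\p S$. By the maximum principle $U\geq1$.

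Write $U=1+(1-q^2)Y$. Then $Y\geq0$ is smooth for $|q|\leq1$. Regard $q$ as the height function on the unit sphere $S^4$, on whose functions the Laplacian acts as $(1-q^2)\p_q^2-4q\p_q$. The equation $L_+U=0$ becomes
\[
Y_{\sigma\sigma}+\frac{R'}{R}Y_\sigma+\Delta_{S^4}Y=2Y\qquad\text{on }\bbR\times S^4 .
\]

\begin{lemma}
The function $Y$ depends only on $\sigma$.
\end{lemma}
\begin{proof}
Let $Y_0(\sigma)$ be the integral of $Y$ over $S^4$. Let $Y_\lambda(\sigma)$ be its integral against an eigenfunction of $-\Delta_{S^4}$ with eigenvalue $\lambda>0$. Then
\[
Y_\lambda''+\frac{R'}{R}Y_\lambda'=(2+\lambda)Y_\lambda ,
\]
and likewise for $\lambda=0$. Since $Y\geq0$, we have $|Y_\lambda|\leq AY_0$. If $Y_0$ has a zero, it is a double zero, so $Y_0\equiv0$ and $Y\equiv0$.

Otherwise $p=Y_0'/Y_0$ is defined on all of $\bbR$ and satisfies $p'\leq2+|p|-p^2$. This forces $|p|\leq2$, as $p$ would otherwise blow up in finite time. The bounded function $h=Y_\lambda/Y_0$ therefore solves $h''+\kappa h'=\lambda h$ with $|\kappa|\leq5$. At a maximum point of $h-\epsilon\sqrt{1+\sigma^2}$ we get $\lambda h\leq6\epsilon$. Letting $\epsilon\to0$ gives $h\leq0$. The same applies to $-h$. So every $Y_\lambda$ with $\lambda>0$ vanishes.
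\end{proof}

As a function of $y$, $Y$ solves $((y^2+k^2)Y')'=2Y$. So $\Phi=\frac12(y^2+k^2)Y'$ satisfies $\Phi'=Y\geq0$ and (\ref{Phi}). The function $x_1-y-(1-q^2)\Phi$ depends only on $q$ and is annihilated by $L$, so it is affine in $q$. By Section \ref{strips} we are in case (3). This completes the proof of Theorem \ref{main}.

\subsection{Proof of Theorem \ref{proper}}
We have just seen that if $\phi$ is proper, any scalar-flat toric metric is on the list in Theorem \ref{main}. All the metrics on the list are complete, which proves (1).

Suppose that $P$ contains no line. If a metric exists, then $P$ is unbounded and $E=\emptyset$. So $\gamma$ is the lattice arclength parametrisation of $\p P$, and (b) is (\ref{crit}). Conversely, let $P$ be unbounded and let (\ref{crit}) hold. Both halves of $\p P$ have infinite Euclidean length, so $t$ is unbounded on both. The lattice arclength parametrisation is then a profile with $E=\emptyset$, and is therefore complete. For each $v\in\rec\ov P$, Proposition \ref{exist} gives a metric on the toric manifold with polygon $\ov P$, which is $X$. The bijection is that of case (4). \qed

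\section{Cusps}
In this section we prove Theorem \ref{finite}.

\subsection{Finitely many edges}
Suppose that $W$ has finitely many edges. Then $\bbR\setminus E$ has finitely many components and full measure, so $E$ is finite and $\gamma$ has finitely many affine pieces. We claim that such a profile is complete if and only if every point of $E$ is a cusp. Sufficiency is Lemma \ref{bend}.

Suppose that $t_0\in E$ is not a cusp. Then the jump of $\gamma$ at $t_0$ is zero or is parallel to one of the two adjacent edges, say the one on the right. Let $\ell$ be the primitive affine function defining that edge. Then $\ell(\gamma(t))$ vanishes just to the right of $t_0$, and is $O(t_0-t)$ just to the left. By Lemma \ref{smooth} and (\ref{f}), as $H$ decreases to $t_0$,
\[
V_0(H,0)=\int\frac{\ell(\gamma(t))}{|t-H|^3}\,dt=O\Big(\frac1{H-t_0}\Big).
\]
So a path running close to this edge reaches $t_0$ in finite length, and $\gamma$ is not complete. This proves the claim.

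The cusps correspond to pairwise disjoint closed bounded sides of $C$, and these sides make up $C\setminus W$. Conversely, given $W$ as in the theorem, parametrise the remaining sides by lattice length and jump across the deleted ones. This gives a profile whose non-regular points are all cusps. The first part of Theorem \ref{finite} follows.

\subsection{A Cantor set of ends}
Take $v=0$ throughout. Start from
\[
\gamma_0(t)=(0,1-t)\quad(t<0),\qquad \gamma_0(t)=(1+t,0)\quad(t\geq0),
\]
which has one cusp and no vertices.

A cusp $t_0$ between two edges, with jump from $p$ to $p'$, can be split as follows. Choose a point $m$ outside $C$ and close to the midpoint of $[p,p']$. Choose a primitive vector $e$ whose direction lies strictly between those of $m-p$ and $p'-m$. On $[t_0-\epsilon,t_0+\epsilon)$ replace $\gamma(t)$ by $m+(t-t_0)e$. For small $\epsilon$ the result is a profile with cusps at $t_0\pm\epsilon$ and no new vertices. The change in $\gamma$ is bounded and is supported on an interval of length $2\epsilon$. So as $\epsilon\to0$, the new $V$ converges to the old one uniformly on compact subsets of $\ov\bbH\setminus E$.

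Let $U_0=\{z\in\ov\bbH:|z|<1\}$. We construct inductively profiles $\gamma_n$ with $2^n$ cusps, and sets $U_n$ with $\ov{U_n}\subset U_{n-1}$. Each $U_n$ is a union of relatively open half-discs with disjoint closures, centred at the cusps of $\gamma_n$, whose radii have sum at most $2^{-n}$. We require that
\begin{equation}\label{dist}
\operatorname{dist}_{\gamma_n}(\ov\bbH\setminus U_0,\,U_j)>j\qquad(1\leq j\leq n).
\end{equation}
Each of these inequalities involves only the values of $V$ on the compact set $\ov{U_0}\setminus U_j$, where $V$ is continuous and positive. So they persist if we split every cusp of $\gamma_n$ inside $U_n$ with $\epsilon$ small enough. This defines $\gamma_{n+1}$. Since $\gamma_{n+1}$ is complete, we can then choose $U_{n+1}$ so small that (\ref{dist}) holds for $j=n+1$.

The set $Z=\bigcap U_n$ is a Cantor set of measure zero in $\bbR$. Near each point outside $Z$ the $\gamma_n$ are eventually independent of $n$. They are uniformly bounded on $[-1,1]$ by convexity. Let $\gamma$ be their limit, extended to $Z$ by right-continuity. The inequalities
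\[
\det\big(\gamma(t_2)-\gamma(t_1),\gamma(t_3)-\gamma(t_2)\big)\geq0\qquad(t_1<t_2<t_3)
\]
pass to the limit, and $\gamma=\gamma_0$ outside $[-1,1]$. So $\gamma$ is a profile, regular outside $Z$.

By dominated convergence, the functions $V$ of the $\gamma_n$ converge to that of $\gamma$ uniformly on compact subsets of $\ov\bbH\setminus Z$. By (\ref{dist}), every point of $Z$ is at infinite distance. Hence $E=Z$ and $\gamma$ is complete. The orbit space is $\ov\bbH\setminus Z$, which has one end for each point of $Z\cup\{\infty\}$. The same is then true of $X$. \qed

\begin{thebibliography}{99}
\bibitem{a1} M. Abreu, \emph{K\"ahler geometry of toric varieties and extremal metrics}, Internat. J. Math. 9 (1998), 641--651.
\bibitem{a2} M. Abreu, \emph{K\"ahler geometry of toric manifolds in symplectic coordinates}, Fields Inst. Commun. 35 (2003), 1--24.
\bibitem{as} M. Abreu and R. Sena-Dias, \emph{Scalar-flat K\"ahler metrics on non-compact symplectic toric $4$-manifolds}, Ann. Global Anal. Geom. 41 (2012), 209--239.
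\bibitem{akl} M. Anderson, P. Kronheimer and C. LeBrun, \emph{Complete Ricci-flat K\"ahler manifolds of infinite topological type}, Comm. Math. Phys. 125 (1989), 637--642.
\bibitem{acgt} V. Apostolov, D. Calderbank, P. Gauduchon and C. T{\o}nnesen-Friedman, \emph{Hamiltonian $2$-forms in K\"ahler geometry, II}, J. Differential Geom. 68 (2004), 277--345.
\bibitem{ag} D. Armitage and S. Gardiner, \emph{Classical potential theory}, Springer, 2001.
\bibitem{cs} D. Calderbank and M. Singer, \emph{Einstein metrics and complex singularities}, Invent. Math. 156 (2004), 405--443.
\bibitem{d1} S. Donaldson, \emph{A generalised Joyce construction for a family of nonlinear partial differential equations}, J. G\"okova Geom. Topol. 3 (2009), 1--8.
\bibitem{d2} S. Donaldson, \emph{Constant scalar curvature metrics on toric surfaces}, Geom. Funct. Anal. 19 (2009), 83--136.
\bibitem{f} Y. Feng, \emph{Examples of toric scalar-flat K\"ahler surfaces with mixed-type ends}, arXiv:2411.01459.
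\bibitem{frw} C. FitzGerald, B. Rodin and S. Warschawski, \emph{Estimates of the harmonic measure of a continuum in the unit disk}, Trans. Amer. Math. Soc. 287 (1985), 681--685.
\bibitem{j} D. Joyce, \emph{Explicit construction of self-dual $4$-manifolds}, Duke Math. J. 77 (1995), 519--552.
\bibitem{kl} Y. Karshon and E. Lerman, \emph{Non-compact symplectic toric manifolds}, SIGMA 11 (2015), 055.
\bibitem{l} C. LeBrun, \emph{Explicit self-dual metrics on $\mathbb{CP}_2\#\cdots\#\mathbb{CP}_2$}, J. Differential Geom. 34 (1991), 223--253.
\bibitem{lj} A.-M. Li and F. Jia, \emph{A Bernstein property of some fourth order partial differential equations}, Results Math. 56 (2009), 109--139.
\bibitem{sd} R. Sena-Dias, \emph{Uniqueness among scalar-flat K\"ahler metrics on non-compact toric $4$-manifolds}, arXiv:1908.09789.
\bibitem{w0} B. Weber, \emph{Classification of polytope metrics and complete scalar-flat K\"ahler $4$-manifolds with two symmetries}, arXiv:1509.04585.
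\bibitem{w1} B. Weber, \emph{A classification of scalar-flat toric K\"ahler instantons in dimension $4$}, arXiv:2104.00892.
\bibitem{w2} B. Weber, \emph{Asymptotic geometry of toric K\"ahler instantons}, arXiv:2208.00997.
\bibitem{z} B. Zhou, \emph{The Bernstein theorem for a class of fourth order equations}, Calc. Var. Partial Differential Equations 43 (2012), 25--44.
\end{thebibliography}

\end{document}
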